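# Beyond VCG: Optimal Inapproximability of Truthful Auctions with Coverage Valuations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mossel, Papadimitriou, Schapira and Singer proved that polynomial-time VCG-based mechanisms for two capped-additive bidders cannot beat ratio 3/4 unless NP ⊆ P/poly. We prove an optimal bound for *all* universally truthful mechanisms when valuations are explicit coverage functions, which are sums of the simplest capped-additive functions. For any fixed number $n\ge2$ of bidders, no such mechanism beats the trivial ratio $1/n$ unless NP = RP. With $m$ items, none achieves $m^{-1/2+\eta}$ unless NP has randomized quasi-polynomial algorithms. This answers the coverage case of a question of Dobzinski and Vondrák. For capped-additive valuations themselves, we prove the optimal bound for VCG-based mechanisms assuming only NP ≠ RP.

## 1. Introduction

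There are $n$ bidders and $m$ items, and items may be left unallocated. A valuation is *capped additive* if $v(S)=\min\{B,\sum_{j\in S}a_j\}$. It is a *coverage* valuation if

$$v(S)=\sum_{E}w_E\,\mathbf 1[S\cap E\ne\emptyset],$$

where the item sets $E$ and the rational weights $w_E\ge0$ are listed in the input. Each summand is the capped-additive function $\min\{w_E,\,w_E|S\cap E|\}$. Additive valuations belong to both classes.

A randomized mechanism is *universally truthful* if it is truthful for every fixing of its coins. It is *maximal-in-range* (MIR, or VCG-based) if, for every fixing of its coins, it maximizes welfare exactly over a set of allocations that does not depend on the bids. Both notions include deterministic mechanisms. An *$\alpha$-approximation* has expected welfare at least $\alpha\cdot\mathrm{OPT}$ on every input. Polynomial time means polynomial in the input length.

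### Previous results

**MIR mechanisms.** Mossel et al. [1] ruled out ratio $3/4+\varepsilon$ for two capped-additive bidders. They asked whether their assumption NP ⊄ P/poly can be weakened, and whether such bounds extend to all truthful mechanisms.

Buchfuhrer and Umans [2] obtained the optimal ratio $\max\{1/n,\,m^{-1/2+\eta}\}$ for deterministic MIR mechanisms. Dughmi, Fu and Kleinberg [3] obtained $1/n+\varepsilon$ for randomized MIR mechanisms with fixed $n$, for both capped-additive and coverage valuations. See also [4, 5]. All these bounds assume NP ⊄ P/poly.

**General truthful mechanisms.** Dobzinski [6] proved an $m^{-1/2+\eta}$ bound for submodular valuations given by value oracles. Dobzinski and Vondrák [7] proved the same bound for a succinct class of submodular valuations, assuming NP ≠ RP. Qiu and Weinberg [8] sharpened the lower-order terms under a stronger assumption.

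The valuations in [7] are described by circuits that simulate the mechanism under attack. That paper asks for impossibility results for specific bidding languages, naming budget-additive (that is, capped-additive), coverage and XOS.

For coverage valuations, the best bound I know of against all universally truthful mechanisms is the algorithmic threshold $1-1/e$ [9]. Dughmi and Vondrák [10, Figure 1] record the gap between $1-1/e$ and $m^{-1/2}$.

### New results

Fix $\varepsilon\in(0,1]$ and $\eta\in(0,1/2)$, which we may assume rational. Let $n=n(m)$ be polynomial-time computable, with $2\le n\le m^{1/2-\eta}$ for large $m$.

**Theorem 1 (all truthful mechanisms).** There is an absolute constant $c_0>0$ with the following property. Suppose a polynomial-time universally truthful mechanism for $n$ bidders with coverage valuations is a $(1+\varepsilon)/n$-approximation.

1. If $n\le 2^{(\log m)^{c_0}}$ for large $m$, in particular if $n$ is constant, then NP = RP.
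2. In every case, $\mathrm{NP}\subseteq\mathrm{RTIME}(2^{\operatorname{polylog}N})$.

**Theorem 2 (a single cap).** If a polynomial-time randomized MIR mechanism for $n$ capped-additive bidders is a $(1+\varepsilon)/n$-approximation, then NP = RP.

Taking $n=\lfloor m^{1/2-\eta/2}\rfloor$ rules out ratio $m^{-1/2+\eta}$ in both settings, under the respective assumptions. The ratios are optimal: selling all items as one bundle gives $1/n$, and a deterministic MIR mechanism gives $\Omega(m^{-1/2})$ [11].

Theorem 1 is the main result. Explicit coverage valuations admit a $(1-1/e)$-approximation that is truthful *in expectation* and runs in expected polynomial time [12]. Theorem 1 therefore separates the two notions of truthfulness by a factor $m^{1/2-o(1)}$ on this class. It also shows that the demand oracle used by universally truthful mechanisms, such as the $\Omega(1/\log\log m)$-approximation of [13], cannot be dropped even for explicit coverage valuations.

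Theorem 2 strengthens the main theorem of [1] and its capped-additive successors in [2–5]. It answers the question in [1] about the complexity assumption.

### Idea of the main proof

Following the direct hardness approach of [6], we study the menu offered to one bidder. A nontrivial approximation ratio forces this menu to contain bundles that are profitably correlated with a random valuation.

If the valuation is resampled, concentration shows that *every small subset* of such a bundle extends to a new profitable bundle. We place a hitting-set instance on the old bundle and use coverage terms to require that the new bundle hit it. When a small hitting set exists, the mechanism must comply.

The mechanism then either reveals a nontrivial hitting set or keeps nearly all of the old bundle. In the second case the bundle must grow, because the old bundle is uncorrelated with the new valuation. This can happen only a few times.

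## 2. Tools

**Menus.** Fix the coins of a universally truthful mechanism and all reports except bidder $i$'s. Let the *menu* $\mathcal M$ be the set of bundles that $i$ can obtain. By truthfulness, each $S\in\mathcal M$ has a single price $p(S)$, and reporting $v$ yields a bundle maximizing $v(S)-p(S)$ over $\mathcal M$. Our reduction never needs to compute prices.

**Talagrand's inequality** [14]. Let $F$ be convex and $\sigma$-Lipschitz in the Euclidean norm, and let $\chi$ be a vector of independent uniform signs. Then

$$\Pr\big[|F(\chi)-\operatorname{median}F|\ge t\big]\le4e^{-t^2/(16\sigma^2)}.$$

**Label Cover** (Moshkovitz and Raz [15]). An instance consists of a bipartite graph with edge set $\mathcal E$, alphabets $\Sigma,\Sigma'$, and maps $\pi_e:\Sigma\to\Sigma'$. A labeling satisfies $e=(a,b)$ if $\pi_e$ sends the label of $a$ to the label of $b$.

For $2\le 1/s\le\operatorname{polylog}N$, a 3SAT formula of size $N$ reduces to an instance with $N^{1+o(1)}$ edges and alphabets of size $2^{\operatorname{poly}(1/s)}$. The reduction takes time polynomial in $N$ and the alphabet sizes. If the formula is satisfiable, some labeling satisfies all edges. Otherwise every labeling satisfies at most an $s$ fraction.

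Implicit constants may depend on $\varepsilon$, $\eta$ and the mechanism. Instances are assumed sufficiently large.

## 3. A hitting-set gap

For constant $k$, the following gap is known from [16]. We need slowly growing $k$, so we give a proof in the style of the standard reductions from Label Cover to covering problems.

**Lemma 3.** Let $k$ be a power of two with $2\le k\le\operatorname{polylog}N$. From a 3SAT formula of size $N$ one can construct, in time $N^{O(1)}2^{\operatorname{poly}(k)}$, a hypergraph $\mathcal H$ on a set $V$ of at most $N^2$ vertices such that:

- if the formula is satisfiable, $\mathcal H$ has a hitting set of size at most $|V|/k$;
- otherwise, every hitting set has size greater than $(1-1/k)|V|$.

*Proof.* Take a Label Cover instance with $s=1/(256k^5)$. Put $Q=8k^2$ and $h=1+\lceil\log_2|\Sigma|\rceil$. Choose a field $\mathbb F$ of characteristic two with $Qh\le|\mathbb F|<2Qh$, and a set $W\subseteq\mathbb F$ of density $1/k$. Assign distinct polynomials $f_\sigma$ of degree less than $h$ to the labels $\sigma\in\Sigma$. In $Z=\mathbb F^3$ define

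$$C_\sigma=\{(x,\alpha,\beta):\alpha f_\sigma(x)+\beta\in W\},\qquad \operatorname{List}(I)=\{\sigma:C_\sigma\cap I=\emptyset\}\quad(I\subseteq Z).$$

Each $C_\sigma$ has density $1/k$. Two distinct such sets intersect in density at most $1/k^2+h/(k|\mathbb F|)\le 1/k^2+1/(8k^3)$.

Take any $Q$ labels. The number of their sets containing a random point has mean $Q/k$ and variance at most $Q/k+Q^2/(8k^3)$. By Chebyshev's inequality it is zero with probability at most $1/(4k)$. Hence

$$|I|\ge |Z|/(2k)\quad\Longrightarrow\quad|\operatorname{List}(I)|<Q.\tag{1}$$

Let $V=\mathcal E\times Z$. Say that the *cloud* $\{f\}\times Z$ belongs to the left endpoint of the edge $f$.

Consider any edges $e=(a,b)$ and $e'=(a',b)$, any clouds $f,f'$ belonging to $a,a'$ respectively, and any $I,I'\subseteq Z$. We allow $e=e'$ and $f=f'$. If

$$\pi_e(\operatorname{List}(I))\cap\pi_{e'}(\operatorname{List}(I'))=\emptyset,$$

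include the hyperedge $(\{f\}\times I)\cup(\{f'\}\times I')$. Since $|Z|=\operatorname{poly}(k)$, the size and time bounds hold.

*Completeness.* Given a labeling $\sigma$ satisfying all edges, select $C_{\sigma(a)}$ in every cloud belonging to $a$. This selects $|V|/k$ vertices. If a hyperedge were missed, then $\sigma(a)\in\operatorname{List}(I)$ and $\sigma(a')\in\operatorname{List}(I')$. These labels have equal projections, a contradiction.

*Soundness.* Suppose a hitting set omits at least $|V|/k$ vertices. In at least a $1/(2k)$ fraction of the clouds, the omitted part has density at least $1/(2k)$. Call $a$ *good* if it owns such a cloud. Choose one, and let $L_a$ be the list of its omitted part. By (1), $|L_a|<Q$.

Since $a$ owns $\deg(a)$ clouds, at least a $1/(2k)$ fraction of the edges have a good left endpoint. For any two such edges $e=(a,b)$ and $e'=(a',b)$, the sets $\pi_e(L_a)$ and $\pi_{e'}(L_{a'})$ intersect, since otherwise a hyperedge is missed. In particular, the lists are nonempty.

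Label each good $a$ uniformly from $L_a$. For each $b$ with a good neighbor, fix one edge $e'=(a',b)$ with $a'$ good, and label $b$ uniformly from $\pi_{e'}(L_{a'})$. The expected fraction of satisfied edges is at least $1/(2kQ^2)>s$. So the formula is satisfiable. ∎

## 4. Proof of Theorem 1

Put $\theta=\varepsilon/100$, and let $D$ be the least integer with $q:=2^{-D}\le\theta/n$. Define

$$\gamma=\frac{\theta}{D},\qquad \lambda=\frac{\theta\gamma}{3},\qquad g=\frac{\theta\gamma qm}{4n}.$$

Then $1/\lambda=O(\log n)$ and $g=\Theta(m/(n^2\log n))$. Choose an integer $L=O(\log^2 n)$, then $\delta$, and then a power of two $k=O(\log^7 n)$, so that

$$L\ge\frac8\lambda\ln\frac{em}{g},\qquad \delta=\frac{\lambda}{2L},\qquad \frac1k\ln\frac{ekm}{g}\le\frac{\delta^2}{128}.\tag{2}$$

In particular $2\delta\le\lambda/4$ and $4/k\le\delta$. Since $m/n^2\ge m^{2\eta}$, for large $m$ we have

$$g/k\ge m^\eta\qquad\text{and}\qquad\delta^2g\ge m^\eta.\tag{3}$$

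### 4.1 Finding a useful menu

Draw additive valuations as follows, independently for each bidder and item. For $d=1,\dots,D$, with probability $2^{-d}$ the item has *level* $d$ and value $\theta^{D-d}$. With the remaining probability $q$ it has value zero.

Run the mechanism on these valuations. Define $z_d$ so that $2^{-d}mz_d$ is the expected number of items allocated to a bidder for whom they have level $d$.

**Lemma 4.** Some $d<D$ satisfies $z_{d+1}>(1+\gamma)z_d+\gamma$.

*Proof.* Feasibility gives $\sum_d2^{-d}z_d\le1$. Thus $z_1\le2$ and $\min_dz_d\le1/(1-q)\le1+\theta$.

If the lemma fails, then for all $d\le d'$,

$$1+z_{d'}\le(1+\gamma)^D(1+z_d)\le(1+2\theta)(1+z_d).$$

Hence every $z_d$ is at most $3$, and $z_D\le1+6\theta$. The expected welfare is therefore

$$qm\sum_{d=1}^D(2\theta)^{D-d}z_d\le(1+13\theta)\,qm.$$

On the other hand, $\mathbb E\,\mathrm{OPT}\ge m(1-(1-q)^n)\ge(1-\theta)nqm$. The approximation guarantee gives expected welfare at least $(1+100\theta)(1-\theta)qm\ge(1+98\theta)qm$, a contradiction. ∎

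Fix this $d$ and choose a bidder $i$ uniformly. Let $U$ contain all of $i$'s items of level $d+1$, and each of $i$'s items of level $d$ independently with probability $1/2$. For $j\in U$, let $\chi_j=1$ if $j$ has level $d+1$, and $\chi_j=-1$ otherwise.

The *context* consists of $i$, $U$, the values of $i$ outside $U$, the other bidders' valuations, and the mechanism's coins. It determines $i$'s menu $(\mathcal M,p)$. Both ways of entering $U$ have probability $2^{-d-1}$, so given the context, $\chi$ is uniform on $\{\pm1\}^U$. Write

$$\|S\|=|S\cap U|,\qquad \chi(S)=\sum_{j\in S\cap U}\chi_j.$$

Let $b=\theta^{D-d-1}/2$. Let $y$ be the additive valuation that agrees with $i$'s valuation outside $U$ and equals $b(1+\theta)$ on each item of $U$. Then $y$ is determined by the context, and $i$'s valuation is $y+b(1-\theta)\chi$.

For $S\in\mathcal M$ define

$$c(S)=\frac1b\Big(\max_{S'\in\mathcal M}\big[y(S')-p(S')\big]-\big[y(S)-p(S)\big]\Big).$$

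Thus $c\ge0$, and $c(S^*)=0$ for some $S^*$ determined by the context.

**Lemma 5.** With probability at least $g/m$ over the context and $\chi$,

$$\Gamma:=\max_{S\in\mathcal M}\big[\chi(S)-\lambda\|S\|-c(S)\big]\ge g.$$

*Proof.* Let $S$ be the bundle $i$ receives on the sampled valuations. By truthfulness it maximizes $(1-\theta)\chi(S)-c(S)$. Comparing with $S^*$ and using $\mathbb E\,\chi(S^*)=0$ gives

$$\mathbb E\big[(1-\theta)\chi(S)-c(S)\big]\ge0.$$

By the definition of $z_d$ and Lemma 4,

$$\mathbb E\Big[\chi(S)-\frac\gamma3\|S\|\Big]=\frac{2^{-d-1}m}{n}\Big[\Big(1-\frac\gamma3\Big)z_{d+1}-\Big(1+\frac\gamma3\Big)z_d\Big]\ge\frac{qm\gamma}{2n}.$$

Adding $\theta$ times the second inequality to the first gives $\mathbb E\,\Gamma\ge2g$. The claim follows because $\Gamma\le m$. ∎

### 4.2 Small subsets survive resampling

**Lemma 6.** Fix the context, and let $\chi,\chi'$ be uniform sign vectors on $U$. Except with probability $8m\,e^{-\delta^2g/128}$, the following holds.

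For every $S\in\mathcal M$ with $s:=\|S\|\ge g$, and every $R\subseteq S\cap U$ with $|R|\le s/k$, there is $S'\in\mathcal M$ with

$$R\subseteq S',\qquad\|S'\|=s,\qquad\chi'(S')-c(S')\ge\chi(S)-c(S)-\delta s.$$

*Proof.* For an integer $s\ge g$ and a set $R\subseteq U$ with $|R|\le s/k$, define

$$F_{R,s}(x)=\max\{x(S)-c(S):S\in\mathcal M,\ R\subseteq S,\ \|S\|=s\},\qquad x\in\mathbb R^U,$$

whenever such bundles exist. This function is convex and $\sqrt s$-Lipschitz. By Talagrand's inequality, at a random sign vector it differs from its median by at least $\delta s/2$ with probability at most $4e^{-\delta^2s/64}$.

For each $s$, the number of sets $R$ is at most $(ekm/s)^{s/k}\le e^{\delta^2s/128}$, by (2). Take a union bound over $R$, $s$ and the two vectors. Outside the stated probability, $F_{R,s}(\chi')\ge F_{R,s}(\chi)-\delta s$ for all $R$ and $s$. A maximizer for $F_{R,s}(\chi')$ is the required $S'$. ∎

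### 4.3 The reduction

Given a formula of size $N$, put $m=N^{\lceil2/\eta\rceil}$ and construct $\mathcal H$ by Lemma 3. By (3), $|V|\le g/k$.

Guess $d$ uniformly from $\{1,\dots,D-1\}$ and sample a context. Keep it fixed, including the mechanism's coins, for all the calls below. Draw independent uniform sign vectors $\chi_0,\dots,\chi_L$ on $U$, and put $\lambda_t=\lambda-t\delta\ge\lambda/2$.

For $t=0,1,\dots,L$, do the following.

1. If $t=0$, let $\mathcal H_0$ have no hyperedges. Otherwise let $\mathcal H_t$ consist of $\lfloor|T_{t-1}|/|V|\rfloor$ vertex-disjoint copies of $\mathcal H$, placed on the items of $T_{t-1}$.
2. Have bidder $i$ report
$$v_t(S)=y(S)+b\big(\chi_t(S)-\lambda_t\|S\|\big)+bm\sum_{E\in\mathcal H_t}\mathbf 1[S\cap E\ne\emptyset].$$
Let $S_t$ be the bundle $i$ receives, and put $T_t=S_t\cap U$.
3. Accept if $S_t$ meets some copy of $\mathcal H$ in a hitting set of size at most $(1-1/k)|V|$.

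Reject if no round accepts.

The additive part of $v_t$ gives each item of $U$ weight at least $b(\theta-\lambda_t)\ge0$. So $v_t$ is a coverage valuation. By Lemma 3, an unsatisfiable formula is never accepted.

### 4.4 Satisfiable formulas are accepted

Suppose the formula is satisfiable and $d$ was guessed correctly. For the analysis, run all rounds even after acceptance. Define the score

$$\sigma_t(S)=\chi_t(S)-\lambda_t\|S\|-c(S)\le m.$$

By truthfulness, $S_t$ maximizes over $\mathcal M$ the quantity

$$\sigma_t(S)-m\cdot\#\{E\in\mathcal H_t:S\cap E=\emptyset\}.\tag{4}$$

Consider three events.

- **(A)** $\sigma_0(S_0)\ge g$.
- **(B)** The conclusion of Lemma 6 holds for $(\chi_{t-1},\chi_t)$ for every $t\ge1$.
- **(C)** For every $t\ge1$ with $|T_{t-1}|\ge g$, we have $\chi_t(T_{t-1})\le\delta|T_{t-1}|$.

Event (A) has probability at least $g/m$ by Lemma 5. Given the context, $\chi_t$ is independent of $T_{t-1}$, so Hoeffding's inequality bounds the failure probability of (C) by $Le^{-\delta^2g/2}$. By Lemma 6 and (3), all three events hold with probability at least

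$$\frac gm-9Lm\,e^{-m^\eta/128}\ge\frac g{2m}.$$

Assume that they do.

**Claim 1.** $\sigma_t(S_t)\ge g$ for all $t$. In particular $|T_t|\ge g$.

*Proof.* The case $t=0$ is (A). Suppose the claim holds for $t-1$, and let $s=|T_{t-1}|\ge g$.

Each copy of $\mathcal H$ has a hitting set of density at most $1/k$. Their union is a hitting set $R\subseteq T_{t-1}$ of $\mathcal H_t$ with $|R|\le s/k$. By (B), some $S'\in\mathcal M$ contains $R$ and satisfies

$$\sigma_t(S')\ge\chi_{t-1}(S_{t-1})-c(S_{t-1})-(\delta+\lambda_t)s=\sigma_{t-1}(S_{t-1})\ge g.$$

Since $S'$ misses no hyperedge, the maximum of (4) is at least $g$. Hence $\sigma_t(S_t)\ge g$. ∎

**Claim 2.** If round $t\ge1$ does not accept, then $|T_t|\ge(1+\lambda/4)|T_{t-1}|$.

*Proof.* A bundle that misses a hyperedge has value at most $0$ in (4). We just showed that the maximum is at least $g>0$. So $S_t$ hits every hyperedge of $\mathcal H_t$.

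Write $s=|T_{t-1}|$ and $s'=|T_t|$. Since the round does not accept, $S_t$ omits less than a $1/k$ fraction of each copy. Fewer than $|V|\le s/k$ items of $T_{t-1}$ lie outside the copies. Thus $|T_{t-1}\setminus T_t|\le2s/k$, and

$$|T_t\,\triangle\,T_{t-1}|\le s'-s+4s/k\le s'-s+\delta s.$$

Claim 1 and $c\ge0$ give $\chi_t(T_t)\ge\lambda_ts'\ge\lambda s'/2$. Together with (C), this yields

$$\frac{\lambda s'}2\le\chi_t(T_t)\le\chi_t(T_{t-1})+|T_t\,\triangle\,T_{t-1}|\le s'-s+2\delta s.$$

Since $2\delta\le\lambda/4$, we obtain $s'\ge\frac{1-\lambda/4}{1-\lambda/2}\,s\ge(1+\lambda/4)s$. ∎

If no round accepted, the two claims and (2) would give

$$|T_L|\ge g(1+\lambda/4)^L\ge g\,e^{\lambda L/8}>m,$$

which is impossible. So a satisfiable formula is accepted with probability at least $g/(2mD)\ge1/\operatorname{poly}(m)$. Polynomially many repetitions raise this to $1/2$.

The total running time is $N^{O(1)}2^{\operatorname{poly}(k)}=N^{O(1)}2^{O(\log^Cn)}$ for an absolute constant $C$. This is always quasi-polynomial in $N$, and it is polynomial when $n\le2^{(\log m)^{1/C}}$. Theorem 1 follows with $c_0=1/C$. ∎

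## 5. Proof of Theorem 2

Earlier proofs receive a shattered set as nonuniform advice. We instead use the mechanism to sample coordinates on which any prescribed pattern is likely to be realizable.

### 5.1 A sampling substitute for the Sauer–Shelah lemma

The next lemma plays the role that Ajtai's probabilistic Sauer lemma plays in the appendix of [1]. Its proof uses the known principle that conditioning on random coordinates reduces correlations, as in [17].

**Lemma 7.** Let $\mathcal F\subseteq\{0,1\}^m$ satisfy $\ln|\mathcal F|\ge m^\eta$, and let $N\le m^{\eta/4}$. Perform the following experiment.

1. Choose $r\in\{0,\dots,m^2\}$, $u\in\{1,\dots,m^2\}$ and $j_1,\dots,j_{r+u}\in[m]$ independently and uniformly.
2. Choose $X$ uniformly from $\mathcal F$. Choose $X'$ uniformly from the members of $\mathcal F$ that agree with $X$ at $j_1,\dots,j_r$.
3. Let $i_1,\dots,i_N$ be the first $N$ entries of $j_{r+1},\dots,j_{r+u}$ at which $X$ and $X'$ differ.

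For each fixed $x\in\{0,1\}^N$, with probability at least $m^{-6}$ these entries exist and some $Y\in\mathcal F$ satisfies $Y_{i_l}\oplus X_{i_l}=x_l$ for all $l$.

*Proof.* Entropies are in nats. Put $\Lambda=m^{\eta/3}$ and $K=\lceil400\Lambda\ln m\rceil$.

Reveal $X$ along an infinite sequence of uniform coordinates. At any point, $X$ is uniform on the family $\mathcal G$ of vectors consistent with what has been revealed. Let $\phi$ be the sum of the $m$ coordinate entropies of this distribution. Then $\ln|\mathcal G|\le\phi\le m$.

If $\phi\ge1$, put $u=\lceil\Lambda m/\phi\rceil$, so that $\Lambda\le u\phi/m\le2\Lambda$. Let $\phi_l$ be the value of $\phi$ after $l$ further coordinates are revealed. Call the current state *stable* if

$$\phi\ge1\qquad\text{and}\qquad\mathbb E\,\phi_u\ge\Big(1-\frac1{400\Lambda}\Big)\phi.$$

*Reaching a stable state.* Run at most $K$ phases. In each phase, stop if the state is stable or $\phi<1$. Otherwise reveal the next $u$ coordinates.

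Runs that complete all $K$ phases contribute at most $m(1-1/(400\Lambda))^K\le1$ to the expected final value of $\phi$. So this expectation is at most $m\rho+2$, where $\rho$ is the probability of stopping in a stable state.

In each phase, the expected decrease in $\ln|\mathcal G|$ equals the expected entropy of the revealed bits, which is at most $u\phi/m\le2\Lambda$. Therefore

$$m^\eta\le\ln|\mathcal F|\le2\Lambda K+m\rho+2.$$

Since $\Lambda K=o(m^\eta)$, we get $\rho\ge1/m$.

The number of revealed coordinates and the final $u$ are both at most $m^2$. The experiment guesses them with probability $1/(m^2(m^2+1))$. Condition on a stable state and on correct guesses. Then $X$ and $X'$ are independent and uniform on $\mathcal G$.

*Near-independence.* Let $J$ be the sequence of the next $u$ coordinates. Let $\nu_J$ be the law of $X_J\in\{0,1\}^u$, and let $\mu_J$ be the product of its $u$ marginals. The sequence $\mathbb E\,\phi_l$ is nonincreasing, so the chain rule gives

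$$\mathbb E_J\,\mathrm{KL}(\nu_J\|\mu_J)=\sum_{l=0}^{u-1}\frac{\phi-\mathbb E\,\phi_l}{m}\le\frac{u(\phi-\mathbb E\,\phi_u)}m\le\frac1{200}.$$

By Pinsker's and Jensen's inequalities, the expected total variation distance between $\nu_J$ and $\mu_J$ is at most $1/20$.

*Realizing the pattern.* Given $J$, draw $A$ and $A'$ independently from $\mu_J$. Let $p_j=\Pr[X_j=1]$ in the current state. Binary entropy satisfies

$$H(p)\le6p(1-p)\ln m+\frac1{2m}.$$

To see this, use $H(p)\le p\ln(e/p)$ for $p\le1/2$, and split at $p=m^{-2}$. Since $\phi\ge1$, summing over coordinates gives $\sum_j2p_j(1-p_j)\ge\phi/(6\ln m)$.

Over the choice of $J,A,A'$, the number of positions where $A$ and $A'$ differ is therefore binomial with mean at least $\Lambda/(6\ln m)\ge 2N$. It is at least $N$ with probability $1-o(1)$.

For each $l$ with $x_l=1$, swap the bits of $A$ and $A'$ at their $l$-th disagreement. Do nothing if there are fewer than $N$ disagreements. This operation is an involution that preserves $\mu_J\otimes\mu_J$. So the modified $A$ has law $\mu_J$, and it lies outside the support of $\nu_J$ with probability at most $1/20$.

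Replacing $(A,A')$ by $(X_J,X'_J)$ changes probabilities by at most $2/20$. Thus, with probability at least $1/2$, there are $N$ disagreements and the modified $X_J$ equals $Y_J$ for some $Y\in\mathcal G$. This $Y$ is as required.

The overall probability is at least $1/(2m\cdot m^2(m^2+1))\ge m^{-6}$. ∎

### 5.2 The reduction

We reduce from Exact Cover: given a 0/1 matrix $M$ with $N$ columns, decide whether $Mx=\mathbf 1$ has a solution $x\in\{0,1\}^N$. By padding with zero columns, assume $M$ has at most $N$ rows. Put $m=N^{\lceil4/\eta\rceil}$.

Sample the mechanism's coins once and keep them fixed. This fixes its range. Steps 1 and 2 adapt the counting argument and the subset-sum gadget of [2].

**Step 1: find a large family.** Choose $f:[m]\to[n]$ uniformly. Give bidder $i$ the additive valuation $|S\cap f^{-1}(i)|$, so that $\mathrm{OPT}=m$. Let $G$ be the set of items $j$ that the mechanism gives to $f(j)$.

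Put $a=(1+\varepsilon/2)m/n$. The approximation guarantee implies $\Pr[|G|\ge a]\ge\varepsilon/(2n)$. Reject if $|G|<a$. Otherwise choose a uniform subset $U\subseteq G$ of size $h=\lfloor\varepsilon m/(4n)\rfloor$.

Let $\mathcal R_U$ be the set of maps $U\to[n]$ induced by allocations in the range that allocate all of $U$. A set $U$ can be chosen only if $f|_U\in\mathcal R_U$. So, for fixed coins, it is chosen with probability at most $|\mathcal R_U|\,n^{-h}/\binom{\lceil a\rceil}{h}$. Moreover,

$$\binom mh\Big/\binom{\lceil a\rceil}h\le\Big(\frac m{a-h}\Big)^h\le\Big(\frac n{1+\varepsilon/4}\Big)^h.$$

The probability of choosing a set with $|\mathcal R_U|\le(1+\varepsilon/4)^{h/2}$ is therefore at most $(1+\varepsilon/4)^{-h/2}=o(1/n)$.

Choose a bidder $i$ uniformly, and let $\mathcal F=\{\psi^{-1}(i):\psi\in\mathcal R_U\}$, viewed as a subset of $\{0,1\}^m$. The sizes of these $n$ families have product at least $|\mathcal R_U|$. So with probability $\Omega(1/n^2)$,

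$$\ln|\mathcal F|\ge\frac h{2n}\ln(1+\varepsilon/4)\ge m^\eta.$$

**Step 2: solve linear equations over $\mathcal F$.** Given a system of integer linear equations, we can find a solution in $\mathcal F$ in polynomial time whenever one exists.

Try each possible cardinality of the solution and add it as an equation. Add multiples of this equation to the others to make all coefficients nonnegative, and discard the trial if a right-hand side is negative. Combine the equations as digits in a base larger than every row sum and right-hand side. This gives one equivalent equation $w(S)=t$ for $S\subseteq U$, with $w_j>0$ on $U$. Set $w_j=0$ outside $U$.

Give bidder $i$ the valuation $\min\{2t,2w(S)\}$, and every other bidder the additive valuation $w$. An allocation that gives $S_i$ to bidder $i$ has welfare at most

$$w(U)+\min\{w(S_i),\,2t-w(S_i)\}\le w(U)+t.$$

The welfare equals $w(U)+t$ exactly when all of $U$ is allocated and $w(S_i)=t$. Since the mechanism is MIR, it finds such an allocation whenever a solution exists in $\mathcal F$.

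**Step 3: sample from $\mathcal F$.** Let $\mathcal G\subseteq\mathcal F$ be a nonempty subfamily defined by fixing some coordinates. We use isolation by hashing, as in Valiant and Vazirani [18].

Guess $P\in\{2,4,\dots,2^{m+1}\}$ with $2|\mathcal G|\le P<4|\mathcal G|$. Choose $\beta_0,\dots,\beta_m$ independently and uniformly modulo $P$. Use Step 2 to search for $X\in\mathcal G$ with $\sum_{j=1}^m\beta_jX_j\equiv\beta_0\pmod P$, trying the at most $m+1$ possible integer quotients.

For distinct vectors $X$, these congruences are pairwise independent events of probability $1/P$. So a given $X\in\mathcal G$ is the unique solution with probability at least $(1-|\mathcal G|/P)/P\ge1/(8|\mathcal G|)$. Including the guess of $P$, each member of $\mathcal G$ is output with at least $1/(8(m+1))$ times its uniform probability.

**Step 4: solve the instance.** Run the experiment of Lemma 7, using Step 3 to sample $X$ and $X'$. Reject if any part fails. Every outcome of the ideal experiment retains at least a $1/(64(m+1)^2)$ fraction of its probability.

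Once $X$ is known, $x_l(Y):=Y_{i_l}\oplus X_{i_l}$ is either $Y_{i_l}$ or $1-Y_{i_l}$. So $Mx(Y)=\mathbf 1$ is a system of integer linear equations in $Y$. Search for a solution $Y\in\mathcal F$ by Step 2, and accept if one is found.

Acceptance exhibits an exact cover. Conversely, if an exact cover $x$ exists, Step 1 and Lemma 7 show that we accept with probability $1/\operatorname{poly}(m)$. Repetition places Exact Cover in RP. ∎

## 6. Scope

Both proofs use the approximation guarantee only on additive valuations.

In part 2 of Theorem 1, the hard valuations may have quasi-polynomially many terms in $m$, which is why the stronger assumption is needed. I do not know whether NP ≠ RP suffices for the whole range of $n$.

Theorem 1 does not extend in full to valuations with a single cap, because those admit a polynomial-time universally truthful $\Omega(1/\sqrt{\log m})$-approximation [19]. The power of deterministic non-MIR mechanisms for a single cap is not settled here.
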